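# Kwong's theorem for Hamiltonian systems and higher-order Schrödinger equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hamiltonian system $-\Delta u+u=v^p$, $-\Delta v+v=u^q$ has exactly one positive decaying solution in $\mathbb R^N$, up to translation, and that this solution is nondegenerate. The result holds in every dimension and for all subcritical exponents with $pq>1$. We prove the same for $\Delta^2u-b\Delta u+cu=u^p$ with $b\ge2\sqrt c>0$, and for $(1-\Delta)^su=u^p$ with any real $s\ge1$. The proof replaces Sturm theory by total positivity.

## 1. Introduction

Kwong [K] proved that the positive decaying solution of $-\Delta u+u=u^p$ in $\mathbb R^N$ is unique up to translation. His proof uses Sturm theory for a single second-order equation. It does not apply to two basic extensions:

$$-\Delta u+u=v^p,\qquad -\Delta v+v=u^q,\tag{H}$$

$$\Delta^2u-b\Delta u+cu=u^p,\qquad b\ge2\sqrt c>0.\tag{B}$$

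### Previous results

* For (H), existence below the critical hyperbola is known [FY, BSR], as is radial symmetry for $p,q>1$ [BS]. See the survey [BST]. If $p=q$, then $u=v$ and Kwong's theorem applies. Uniqueness is also known for the system without the linear terms in a ball [D], and for some one-dimensional cooperative systems [ACS]. I know of no nonperturbative uniqueness result for (H) with $N\ge2$ and $p\ne q$, even for ground states.
* For (B), uniqueness for $N=1$ is due to Amick and Toland [AT]. Bonheure, Casteras, dos Santos and Nascimento [BCSN] proved nondegeneracy for $N=1$, and treated minimizers when the fourth-order term is a small perturbation. They explicitly left open the uniqueness and nondegeneracy of the ground state for $b\ge2\sqrt c$.
* Related theorems concern other equations. Frank, Lenzmann and Silvestre [FLS] treated ground states for fractional Laplacians of order below two. Fan, Li and Zhang [FLZ] and Xia, Zhang and Zhang [XZZ] recently treated the Choquard equation.

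### New results

Let $N\ge1$ and
$$P=\prod_{i=1}^k(a_i-\Delta)^{s_i},\qquad 0<a_1<\dots<a_k,\qquad s_i\in[1,\infty).$$
Put $s=\sum s_i$ and $K=P^{-1}$. A *solution* of $Pu=v^p$, $Pv=u^q$ means a pair of positive continuous functions on $\mathbb R^N$, tending to $0$ at infinity, such that
$$u=Kv^p,\qquad v=Ku^q.\tag{1}$$
By symmetry take $p\ge q>0$. Assume
$$0<\delta:=1-\frac1{p+1}-\frac1{q+1}<\frac{2s}N.\tag{2}$$
The first inequality says that $pq>1$, so $p>1$. The second is subcriticality.

**Theorem.** *Assume (2), and either* (I) *$q\ge1$, or* (II) *$q<1$ and $P=1-\Delta$. Then (1) has exactly one solution up to translation. It is smooth, radially decreasing and exponentially decaying. Moreover, if $\phi,\psi\in L^2+L^\infty$ satisfy*
$$P\phi=pv^{p-1}\psi,\qquad P\psi=qu^{q-1}\phi$$
*in distributions, then $(\phi,\psi)=(e\cdot\nabla u,\ e\cdot\nabla v)$ for some $e\in\mathbb R^N$.*

For $P=1-\Delta$ this settles (H) in the whole range (2).

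**Corollary A.** *If $p>1$ and $(N-2s)p<N+2s$, then $Pu=u^p$ has exactly one positive solution in $H^s(\mathbb R^N)$ up to translation. The $L^2$ kernel of $P-pu^{p-1}$ is spanned by $\partial_1u,\dots,\partial_Nu$.*

This includes (B), so it answers the question in [BCSN], for all positive solutions rather than only ground states.

**Corollary B.** *Let $1<\ell<t<\infty$ and $1/\ell-1/t<2s/N$. Suppose that $\ell\le2\le t$ or that $P=1-\Delta$. Then the sharp inequality $\|w\|_t\le C\|Pw\|_\ell$ has a unique real extremal, up to translations and scalar multiples.*

I make no claim for $q<1$ when $P$ has order greater than two.

### Method

Margaliot and Sontag [MS], building on Schwarz, showed that direct sign counting in a nonlinear ODE can be replaced by total positivity of the propagator of its linearization. We apply this idea to the iteration $f\mapsto(K(Kf)^q)^p$ on radial functions. Total positivity makes the iteration order preserving. It also gives the linearization a monotone second eigenfunction.

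Pairing such an eigenfunction with the generator of dilations gives a spectral gap, provided a remainder has the right sign. That pairing appears for the Choquard equation in [FLZ, XZZ], and [XZZ] also uses total positivity.

The main new step is to find classes of profiles, invariant under the iteration, in which our remainder has the right sign (Lemmas 3 and 6). Every solution is then squeezed between two orbits that lie in such a class and have the same limit.

## 2. Total positivity of the kernel

By scaling, assume $a_1=1$. "Increasing" and "decreasing" are meant weakly. We identify a radial function with its profile in $r=|x|$. Put
$$G_a=(a-\Delta)^{-1},\qquad \Lambda=\sum_i s_ia_iG_{a_i},\qquad z_f=-f'/f.$$
For positive radial functions, write $f\preceq g$ if $g/f$ is increasing.

We have $K=\int_0^\infty\kappa(t)e^{-t}e^{t\Delta}dt$, where $\kappa(t)e^{-t}$ is the convolution of the functions $t^{s_i-1}e^{-a_it}/\Gamma(s_i)$. Thus $\kappa$ is positive, increasing, and at most $Ct^{s-1}$. The convolution kernel $K(x)$ is therefore positive, radial and strictly decreasing. It satisfies

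* $K\in L^\rho$ if $0\le1-1/\rho<2s/N$;
* $e^{\lambda|x|}(K+|\nabla K|)\in L^1$ for $\lambda<1$;
* $z_K(r)\to1$ as $r\to\infty$.

The last property follows from Laplace's method: $z_K(r)$ is the mean of $r/2t$ for the weight $\kappa(t)t^{-N/2}e^{-t-r^2/4t}$.

By (2) and Young's inequality, $K$ is bounded as a map
$$L^{(p+1)/p}\to L^{q+1}\quad\text{and}\quad L^{(q+1)/q}\to L^{p+1}.\tag{3}$$

**Lemma 1.** *Let $a>0$ and $b\ge1$. In any dimension, if $f>0$ and $g$ are bounded and radial, and $g/f$ is increasing (or decreasing), then so is $G_a^bg/G_a^bf$. Consequently the same holds for $K$.*

*Proof.* By composition we may assume $1\le b\le2$. Let $p_t(r,\rho)$ be the symmetric radial heat kernel with respect to $\rho^{N-1}d\rho$. Up to a constant, $G_a^b$ has the kernel
$$Q(r,\rho)=\int_0^\infty t^{b-1}e^{-at}p_t(r,\rho)\,dt,$$
which is positive and continuous for $r,\rho>0$. By the Cauchy–Binet formula [Ka], it suffices to prove
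$$Q(r_1,\rho_1)Q(r_2,\rho_2)\ge Q(r_1,\rho_2)Q(r_2,\rho_1)\qquad(r_1<r_2,\ \rho_1<\rho_2).\tag{4}$$

The ratio of the two sides is multiplicative under subdivision of $[r_1,r_2]$ or $[\rho_1,\rho_2]$. So we may assume that these intervals coincide or have disjoint interiors. If they coincide, (4) follows from positive definiteness. Otherwise, by symmetry and continuity, assume $r_2<\rho_1$.

Let $\tau,\tau'$ be independent hitting times of radial Brownian motion, from $r_1$ to $r_2$ and from $\rho_2$ to $\rho_1$. Define
$$c(y)=\int_0^\infty(t+y)^{b-1}e^{-a(t+y)}p_t(r_2,\rho_1)\,dt,\qquad c(\infty)=0.$$
By the strong Markov property and the symmetry of $p_t$, (4) reads
$$\mathbb E\,c(\tau)c(\tau')\ge\mathbb E\,c(\tau+\tau')c(0).$$
Since $1\le b\le2$, the positive function $e^{ay}c(y)$ is concave. Hence $c$ is log-concave, and the inequality holds pointwise. ∎

## 3. Two invariant classes

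For a radial Schwartz function put $f^\sharp=-f'/r$, which is again a radial Schwartz function. A subscript $+$ means that an operator acts on profiles in dimension $N+2$. Direct calculation gives $(\Delta f)^\sharp=\Delta_+f^\sharp$ and $\Delta f=\Delta_+f+2f^\sharp$. By Duhamel's formula,
$$(e^{t\Delta}f)^\sharp=e^{t\Delta_+}f^\sharp,\qquad e^{t\Delta}f=e^{t\Delta_+}f+2t\,(e^{t\Delta}f)^\sharp.\tag{5}$$

Let $\mathcal R$ be the set of smooth, positive, radial, exponentially decaying $f$ such that $f^\sharp>0$ on $[0,\infty)$ and $|D^jf|\le C_jf$ for all $j$. It is invariant under positive powers and under every $G_a^b$ with $b\ge0$. For $f\in\mathcal R$ define
$$m_f=\frac{f^\sharp}f,\qquad \theta_f=-\frac{rf'}f,\qquad \gamma_f=\frac{(1-\Delta)f}{f^\sharp}=\frac1{m_f}-\theta_f+N+\frac{rm_f'}{m_f}.$$
Set
$$\mathcal C=\{f\in\mathcal R:\ m_f\text{ decreasing}\},\qquad \mathcal S=\{f\in\mathcal C:\ \theta_f\text{ increasing},\ \gamma_f\text{ decreasing}\}.$$
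The condition defining $\mathcal C$ says that $\log f$ is convex in $r^2$.

For $f\in\mathcal R$ and $w=Kf$ we have two identities:
$$\theta_w=\frac{K(f\theta_f)}{Kf}-2s+2\frac{\Lambda w}w,\tag{6}$$
$$\gamma_w=\frac{K_+(f^\sharp\gamma_f)}{K_+f^\sharp}+2s-2\sum_is_i(a_i-1)\frac{(G_{a_i}w)^\sharp}{w^\sharp}.\tag{7}$$

Identity (6) is the commutator formula $[x\cdot\nabla,K]=2(s-\Lambda)K$, which follows by Fourier transform.

For (7), note that $\int t\kappa(t)e^{-t}e^{t\Delta}dt=\sum s_iG_{a_i}K$. Integrating (5) therefore gives $w^\sharp=K_+f^\sharp$ and
$$Kg=K_+g+2\sum s_i(G_{a_i}Kg)^\sharp.$$
Take $g=(1-\Delta)f$ and use $G_a(1-\Delta)=1-(a-1)G_a$.

**Lemma 2.** *The class $\mathcal C$ is invariant under positive powers and under every $G_a^b$ with $b\ge0$.*

*Proof.* Powers and positive mixtures preserve log-convexity, so it suffices to show that $e^{t\Delta}$ preserves log-convexity in $r^2$. Write $f=F(y)$ with $y=r^2/4t$. The noncentral chi-square expansion gives
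$$e^{t\Delta}f=e^{-y}\sum_{j\ge0}\frac{c_jy^j}{j!},\qquad c_j=\int_0^\infty F(\eta)\frac{\eta^{j+N/2-1}e^{-\eta}}{\Gamma(j+N/2)}\,d\eta.$$
Integrating by parts, $1-c_j/c_{j+1}$ is the mean of the increasing function $F'/F$ for the weight $F(\eta)\eta^{j+N/2}e^{-\eta}$. By Chebyshev's covariance inequality, this mean increases with $j$. So $c_{j+1}/c_j$ is increasing.

The logarithmic derivative of $\sum c_jy^j/j!$ is the mean of $c_{j+1}/c_j$ for the weights $c_jy^j/j!$. By the same inequality, it increases with $y$. ∎

**Lemma 3.** *The class $\mathcal S$ is invariant under powers with exponent at least $1$, and under $K$. If $f\in\mathcal S$ and $w=Kf$, then $\Lambda w/w$ is increasing. Moreover, $\mathcal S$ contains*
$$E_{\lambda,L}=\exp\big(-\lambda\sqrt{L^2+r^2}\big)\qquad\text{whenever }\lambda\ge1,\ L>0.$$

*Proof.* For $\lambda\ge1$ we have $m_{f^\lambda}=\lambda m_f$, $\theta_{f^\lambda}=\lambda\theta_f$, and
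$$\gamma_{f^\lambda}=\gamma_f-\frac{1-1/\lambda}{m_f}-(\lambda-1)\theta_f.$$
This proves invariance under powers.

For $E_{1,L}$, writing $R=\sqrt{L^2+r^2}$, we find
$$m=1/R,\qquad \theta=r^2/R,\qquad \gamma=N-1+L^2/R+L^2/R^2.$$
Hence $E_{\lambda,L}=E_{1,L}^\lambda\in\mathcal S$.

Now let $f\in\mathcal S$, and put
$$w_0=G_1^{s_1}f,\qquad g=(1-\Delta)w_0=G_1^{s_1-1}f.$$
By Lemma 2, $g,w_0,w\in\mathcal C$. Apply (7) with $G_1^{s_1}$ in place of $K$. The last sum vanishes, so Lemma 1 in dimension $N+2$ shows that $\gamma_{w_0}=g/w_0^\sharp$ is decreasing. Therefore
$$\frac g{w_0}=\gamma_{w_0}m_{w_0}\qquad\text{and}\qquad\frac{g^\sharp}{w_0^\sharp}=m_g\gamma_{w_0}$$
are decreasing, being products of positive decreasing functions.

For $a\ge1$, the function $h=(a-\Delta)w_0=g+(a-1)w_0$ thus satisfies $h\preceq w_0$ and $h^\sharp\preceq w_0^\sharp$. Apply $G_a\prod_{i\ge2}G_{a_i}^{s_i}$ to these relations, in dimensions $N$ and $N+2$ respectively. Lemma 1 gives
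$$w\preceq G_aw,\qquad w^\sharp\preceq(G_aw)^\sharp.$$
In particular, $\Lambda w/w$ is increasing. By Lemma 1 again, every term on the right of (6) is increasing, and every term on the right of (7) is decreasing. So $w\in\mathcal S$. ∎

## 4. Properties of arbitrary solutions

**Lemma 4.** *A nonzero nonnegative pair $(u,v)\in L^{q+1}\times L^{p+1}$ satisfying (1) is a solution.*

*Proof.* Fix $0<\varepsilon<2s/N-\delta$. Suppose $u\in L^{(q+1)/\tau}$ and $v\in L^{(p+1)/\tau}$, where $0<\tau\le1$. Young's inequality gives the same with $\max(\tau-\varepsilon,0)$ in place of $\tau$, because the required gain in reciprocal exponents is at most $\delta+\varepsilon$. Thus $u,v$ are bounded. They are then positive and Lipschitz, and so tend to zero. ∎

For a solution, the next lemma shows that
$$I=\int u^{q+1}=\int u^qKv^p=\int v^{p+1}$$
is finite. Define probability measures and operators by
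$$d\mu=\frac{u^{q+1}dx}I,\quad d\nu=\frac{v^{p+1}dx}I,\quad M\beta=\frac{K(v^p\beta)}u,\quad M^*\alpha=\frac{K(u^q\alpha)}v.$$
The operators $M:L^2(\nu)\to L^2(\mu)$ and $M^*$ are adjoint. They preserve positivity, constants and means, so they are contractions on $L^1$ and $L^2$.

**Lemma 5.** *For every solution, $M$ is compact. After a translation, $u,v\in\mathcal R$, and for large $\lambda$ and $L$,*
$$E_{\lambda,1}\preceq v^p\preceq E_{1,L}.\tag{8}$$

*Proof.* **Decay.** Put $\omega(R)=\sup_{|x|\ge R}u$, and fix $0<\eta<pq-1$. Splitting both convolutions in (1) at distance $\eta R/2$ gives
$$\omega((1+\eta)R)\le C\omega(R)^{pq}+Ce^{-\eta R/4}.$$
Choose $c_0>0$ with $2Ce^{-(pq-1-\eta)c_0}\le1$. Then choose $R_0$ so large that $\omega(R_0)\le e^{-c_0}$ and $\eta R_0/4\ge pqc_0$. Induction gives
$$\omega((1+\eta)^jR_0)\le e^{-c_0(1+\eta)^j}.$$
So $u$ decays exponentially.

Let $q_0=\min(q,1)$, so that $pq_0>1$. The operator $K$ preserves every decay rate $\lambda<1$. Hence $u=O(e^{-\lambda|x|})$ implies $v=O(e^{-q_0\lambda|x|})$ and $v^p=O(e^{-pq_0\lambda|x|})$. Iterating, these bounds hold for every $\lambda<1$. In particular $v^p=O(e^{-(1+2\varepsilon)|x|})$ for some $\varepsilon>0$.

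Since $z_K\to1$, for $|x|,|x-y|\ge1$ we have
$$(K+|\nabla K|)(x-y)\le CK(x)e^{(1+\varepsilon)|y|}.$$
The region $|x-y|<1$ contributes $o(K(x))$ to $u$ and $\nabla u$. By dominated convergence, as $|x|\to\infty$ with $x/|x|\to e$,
$$\frac{u(x)}{K(x)}\to c(e):=\int e^{e\cdot y}v^p(y)\,dy,\qquad \frac{\nabla u(x)}{K(x)}\to-c(e)\,e.$$
Consequently
$$|\nabla u|/u\to1\quad\text{at infinity}.\tag{9}$$

Thus $|\nabla u|\le Cu$, and then $|\nabla v|\le K|\nabla u^q|\le Cv$. It follows that $u$ and $v$ vary by bounded factors on unit balls. Hence $|\nabla K|*v^p\le Cu$ and $|\nabla K|*u^q\le Cv$. Differentiating (1), with one derivative on $K$, now gives inductively $|D^ju|\le C_ju$ and $|D^jv|\le C_jv$.

**Compactness.** The operator $M$ is unitarily equivalent to the operator on $L^2(dx)$ with kernel
$$u(x)^{(q-1)/2}K(x-y)v(y)^{(p-1)/2}.$$
This kernel is at most $Ce^{3|x-y|/4}K(x-y)\chi(y)$, where $\chi$ is bounded and tends to zero. For $q\ge1$ this is immediate. For $q<1$, (9) gives $u(y)\le Ce^{3|x-y|/2}u(x)$, and we can take
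$$\chi^2=u^{q-1}v^{p-1}\le e^{-(pq-1+o(1))|y|}.$$
By Young's inequality, the truncations to $|y|\le R$, $1/R\le|x-y|\le R$ converge in operator norm. They are Hilbert–Schmidt, so $M$ is compact. In particular,
$$\|M\mathbf 1_A\|\to0\quad\text{as }\nu(A)\to0,\tag{10}$$
where $\mathbf 1_A$ denotes multiplication by the indicator of $A$.

**Symmetry.** We use moving planes in integral form [CLO]. Let $\Sigma_\lambda=\{x_1>\lambda\}$, let $x^\lambda$ be the reflection of $x$ in its boundary, and put $u_\lambda(x)=u(x^\lambda)$. On $\Sigma_\lambda$,
$$(u-u_\lambda)(x)=\int_{\Sigma_\lambda}\big[K(x-y)-K(x^\lambda-y)\big](v^p-v_\lambda^p)(y)\,dy,\tag{11}$$
and similarly for $v$. The bracket lies strictly between $0$ and $K(x-y)$.

Set $\alpha_\lambda=(1-u_\lambda/u)^+\mathbf 1_{\Sigma_\lambda}$, and define $\beta_\lambda$ likewise from $v$. On $[0,1]$, both $1-t^p$ and $1-t^q$ are at most $p(1-t)$. Hence
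$$\alpha_\lambda\le pM\beta_\lambda,\qquad \beta_\lambda\le pM^*\alpha_\lambda.$$
By (10), both functions vanish whenever $\nu\{\beta_\lambda>0\}$ is below a fixed positive constant. In particular they vanish for large $\lambda$.

Let $\lambda_0$ be the least number such that they vanish for all $\lambda\ge\lambda_0$. It is finite because $u\to0$. By (11), either both $u$ and $v$ are symmetric about $x_1=\lambda_0$, or $v<v_{\lambda_0}$ throughout $\Sigma_{\lambda_0}$. In the second case $\nu\{\beta_\lambda>0\}\to0$ as $\lambda\uparrow\lambda_0$, contradicting minimality.

For $\lambda>\lambda_0$ the inequalities are strict, since two parallel planes of symmetry would make $u$ periodic. The same argument applies in every direction. So $u$ and $v$ are radial and strictly decreasing about a common point, which we take to be $0$. Finally $u^\sharp=K_+(v^p)^\sharp>0$, and likewise $v^\sharp>0$. Thus $u,v\in\mathcal R$.

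**Barriers.** The left relation in (8) holds because $z_v$ and $z_v/r$ are bounded. For the right one, observe that if $f\in\mathcal R$ and $\liminf_{r\to\infty}z_f>\lambda>0$, then $f\preceq E_{\lambda,L}$ for large $L$.

Choose $\lambda\in(1/p,q_0)$. By (9), $u^q\preceq E:=E_{\lambda,L}$ for large $L$, so $v\preceq KE$ by Lemma 1. Since $\lambda<1$, dominated convergence gives $z_{KE}\to\lambda$. Hence $\liminf z_{v^p}\ge p\lambda>1$, and the observation gives (8). ∎

## 5. A spectral gap

From now on solutions are centered at the origin. Call a solution *good* if

* in case (I), $\Lambda u/u$ and $\Lambda v/v$ are increasing;
* in case (II), $u,v\in\mathcal C$.

**Lemma 6.** *For a good solution in case (II), $\mu(B_R)\le\nu(B_R)$ for all $R$, and $u^q/v$ is decreasing.*

*Proof.* We use the following observation twice. Suppose that $J(0)=J(\infty)=0$, and that $J'$ is a positive function times $\Xi$ on $(0,\infty)$. If $\Xi$ decreases on every interval where $J<0$, then $J\ge0$. Indeed, on a component of $\{J<0\}$, the derivative $J'$ would be negative at some point and positive at a later point.

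First take $J=r^{N-1}uv(z_u-z_v)$. By (H),
$$J'=r^{N-1}(v^{p+1}-u^{q+1}).$$
Where $J<0$ we have $(q+1)z_u<(p+1)z_v$, so $\Xi=v^{p+1}/u^{q+1}-1$ decreases. Thus $J\ge0$, which is the first assertion.

Next set
$$H=u'v'-uv+\frac{v^{p+1}}{p+1}+\frac{u^{q+1}}{q+1}.$$
Then
$$H'=-\frac{2(N-1)}ru'v'=\zeta\,(uv)',\qquad \zeta=\frac{2(N-1)}{1/m_u+1/m_v}.$$
Since $u,v\in\mathcal C$, the function $\zeta$ decreases. Integrating from $r$ to $\infty$ gives $H\le\zeta uv$. Therefore $h=H/(uv)$ satisfies
$$h'=(z_u+z_v)(h-\zeta)\le0.$$

Now take $J=r^{N-1}uv(qz_u-z_v)$. Using (H), and then eliminating $u'v'$,
$$\begin{aligned}J'&=r^{N-1}\big[(1-q)(u'v'+uv)+qv^{p+1}-u^{q+1}\big]\\
&=r^{N-1}uv\Big[(1-q)(h+2)+\frac{pq+2q-1}{p+1}\,\frac{v^p}u-\frac2{q+1}\,\frac{u^q}v\Big].\end{aligned}$$
Where $J<0$ we have $z_v>qz_u$, and hence also $pz_v>z_u$. There $u^q/v$ increases and $v^p/u$ decreases, so the last bracket decreases. Thus $J\ge0$, which is the second assertion. ∎

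Let $\mathcal H$ be the space of radial functions of mean zero in $L^2(\mu)$. Let $\sigma$ be the norm of $M^*$ on $\mathcal H$.

**Proposition 7.** *Every good solution satisfies $pq\,\sigma^2<1$.*

*Proof.* Assume $\sigma>0$. By Lemma 1 and truncation, $M$ and $M^*$ preserve increasing radial functions. The increasing functions form a closed cone in $\mathcal H$ with dense span. So one of them, $\alpha_0$, has a nonzero projection $\alpha$ onto the top eigenspace of the compact nonnegative operator $MM^*|_{\mathcal H}$. Then
$$\alpha=\lim_{j\to\infty}\sigma^{-2j}(MM^*)^j\alpha_0$$
is increasing. Put $\beta=M^*\alpha/\sigma$. Both $\alpha$ and $\beta$ are increasing, nonconstant and of mean zero, and $M\beta=\sigma\alpha$.

We use the following consequence of the layer-cake formula.

$(*)$ If two radial probability measures satisfy $\tau_1(B_R)<\tau_2(B_R)$ for every $R>0$, then every nonconstant increasing function integrable for both has a strictly larger mean under $\tau_1$. The hypothesis holds if $d\tau_1/d\tau_2$ is increasing and nonconstant.

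The divergence theorem gives
$$\int_{B_R}\big(N-(q+1)\theta_u\big)u^{q+1}dx=R\int_{\partial B_R}u^{q+1}>0,$$
and the right side tends to zero as $R\to\infty$. So $(*)$ applies to $\tau_1=\frac{q+1}N\theta_u\mu$ and $\tau_2=\mu$. Arguing in the same way for $v$, we obtain
$$X:=\int\theta_u\alpha\,d\mu>0,\qquad Y:=\int\theta_v\beta\,d\nu>0.$$

Identity (6) gives
$$\theta_u=pM\theta_v-2s+2\Lambda u/u,\qquad \theta_v=qM^*\theta_u-2s+2\Lambda v/v.$$
All terms are square integrable, since $\theta_u,\theta_v=O(r)$. Pairing with $\alpha$ and $\beta$ yields
$$X=p\sigma Y+2R_u,\qquad Y=q\sigma X+2R_v,\tag{12}$$
where
$$R_u=\int\alpha\,\frac{\Lambda u}u\,d\mu,\qquad R_v=\int\beta\,\frac{\Lambda v}v\,d\nu.$$
We claim that $R_u,R_v>0$.

In case (I), $\Lambda u/u$ and $\Lambda v/v$ are positive and increasing. They are nonconstant, because the Fourier multiplier $\Lambda$ has no eigenfunction in $L^2$. The claim follows from $(*)$.

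In case (II), $\Lambda=K$. By the symmetry of $K$,
$$R_u=\frac\sigma I\int uv\beta\,dx,\qquad R_v=\frac\sigma I\int uv\alpha\,dx.$$
Let $\tau$ be the probability measure proportional to $uv\,dx$. By Lemma 6, $d\tau/d\mu\propto v/u^q$ is increasing. It is nonconstant, because $\Delta$ has no eigenfunction in $L^2$. Thus
$$\tau(B_R)<\mu(B_R)\le\nu(B_R)\qquad(R>0),$$
and $(*)$ again proves the claim.

Now (12) gives $X>p\sigma Y>pq\sigma^2X$. ∎

## 6. Existence and uniqueness

Put $\ell=(p+1)/p$. Let $\mathcal X$ be the set of nonnegative radial decreasing $f$ with $\|f\|_\ell=1$. Define
$$Tf=\frac{(K(Kf)^q)^p}{\|(K(Kf)^q)^p\|_\ell},\qquad \Phi(f)=\|Kf\|_{q+1}.$$
By (3), $T:\mathcal X\to\mathcal X$ and $\Phi$ are continuous. The numerator of $T$ is homogeneous of degree $pq\ne1$. Hence, by Lemmas 4 and 5, the map $(u,v)\mapsto v^p/\|v^p\|_\ell$ is a bijection from centered solutions to fixed points of $T$.

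**Lemma 8.** *Every orbit of $T$ is precompact, and all its limit points are fixed.*

*Proof.* This is the usual monotonicity argument for the nonlinear power method [B]. With $g=(Kf)^q$, Hölder's inequality gives
$$\Phi(f)^{q+1}=\int fKg\le\|Kg\|_{p+1}=\int(Tf)\,Kg\le\Phi(f)^q\,\Phi(Tf).\tag{13}$$
So $\Phi(Tf)\ge\Phi(f)$, with equality only if $Tf=f$. Also, the denominator $\|Kg\|_{p+1}^p$ of $T$ stays bounded away from zero along each orbit.

Every $f\in\mathcal X$ satisfies $f\le Cr^{-N/\ell}$. By Helly's theorem and dominated convergence, any sequence in $\mathcal X$ has a subsequence converging in $L^{\ell-\varepsilon}(B_1)$ and in $L^{\ell+\varepsilon}(B_1^c)$. The inequalities in (2) are strict, so for small $\varepsilon$ the operator $K$ maps both spaces boundedly into $L^{q+1}$. Thus $K\mathcal X$ is precompact in $L^{q+1}$, and orbits are precompact.

The limit set of an orbit is forward invariant, and $\Phi$ is constant on it. So it consists of fixed points. ∎

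To turn the spectral gap into local attraction, we need differentiability at a fixed point.

**Lemma 9.** *Let $M$ be an operator between functions on two probability spaces that preserves positivity, constants and means. Suppose it is compact on $L^2$ and bounded from $L^\ell$ to $L^t$, where $1<\ell<t<\infty$. Then $F(\xi)=(M\xi^{2/\ell})^{t/2}$, defined for $0\le\xi\in L^2$, satisfies*
$$\|F(1+h)-1-(t/\ell)Mh\|_2=o(\|h\|_2).$$

*Proof.* Put $\varepsilon=\|h\|_2$ and fix $0<\eta<1/2$. The set $A=\{|h|>\eta\}$ has measure at most $\varepsilon^2/\eta^2$. Write $(1+h)^{2/\ell}=1+g_1+g_2$, where $g_1$ is supported on $A^c$ and $g_2$ on $A$.

Since $|g_1|\le C\eta$, Taylor's formula gives
$$\|(1+Mg_1)^{t/2}-1-(t/\ell)M(h\mathbf 1_{A^c})\|_2\le C\eta\varepsilon.$$
By compactness, as in (10), $\|M(h\mathbf 1_A)\|_2=o(\varepsilon)$.

We also have $|g_2|+|g_2|^\ell\le C_\eta h^2$ and $1/4\le1+Mg_1\le4$. For every $\eta'>0$, all $c\in[1/4,4]$ and all $y\ge-c$,
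$$|(c+y)^{t/2}-c^{t/2}|^2\le\eta'|y|+C_{\eta'}|y|^t.$$
Therefore
$$\|F(1+h)-(1+Mg_1)^{t/2}\|_2^2\le\eta'C_\eta\varepsilon^2+C_{\eta,\eta'}\varepsilon^{2t/\ell}.$$
Recall that $t>\ell$. The result follows on letting $\varepsilon\to0$, then $\eta'\to0$, then $\eta\to0$. ∎

**Good fixed points attract.** Let $f_*$ be the fixed point of a good solution. Write $f=f_*\xi^{2/\ell}$. This identifies $\mathcal X$ homeomorphically with a set of nonnegative radial functions on the unit sphere of $L^2(\nu)$. In this coordinate, $T$ is the composition
$$\xi\ \mapsto\ \xi_1=(M\xi^{2p/(p+1)})^{(q+1)/2}\ \mapsto\ (M^*\xi_1^{2q/(q+1)})^{(p+1)/2},$$
followed by normalization.

By (2), (3) and Lemma 5, Lemma 9 applies to both maps. So the derivative of $T$ at $\xi=1$ is $pq\,M^*M$ followed by projection onto functions of mean zero. On radial functions its norm is $pq\sigma^2<1$. Hence every orbit that enters a sufficiently small neighborhood of $f_*$ converges to $f_*$.

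**The barrier orbits have a common limit.** Start an orbit $(f_j)$ at the normalization of $E_{\lambda,L}$, where $\lambda\ge1$ and $L>0$. Put $u_j=Kf_j$ and $v_j=Ku_j^q$.

In case (I), Lemma 3 shows that $f_j,u_j,v_j\in\mathcal S$, and that $\Lambda u_j/u_j$ and $\Lambda v_j/v_j$ are increasing. In case (II), Lemma 2 shows that $u_j$ and $v_j$ are log-convex in $r^2$.

Take a convergent subsequence of $(f_j)$. By Lemma 8, its limit corresponds to a solution $(u,v)$. Along a further subsequence, $u_j,v_j,\Lambda u_j,\Lambda v_j$ converge almost everywhere, and the limits of $u_j,v_j$ are positive multiples of $u,v$. The properties above pass to the limit, so the solution is good. The whole orbit therefore converges to its fixed point.

Since good fixed points attract, this limit is a locally constant function of $(\lambda,L)$. The parameter set is connected. So all these orbits converge to one good fixed point $f_*$. In particular, a solution exists.

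**Uniqueness.** Let $(u,v)$ be any centered solution. By Lemma 1, $T$ preserves the relation $\preceq$, which is unaffected by normalization. Applying $T^j$ to (8) gives
$$T^jE_{\lambda,1}\preceq v^p\preceq T^jE_{1,L}.$$
Letting $j\to\infty$ yields $f_*\preceq v^p\preceq f_*$. Thus $v^p$ is a multiple of $f_*$. The centered solution is therefore unique, and it is good.

## 7. Nondegeneracy and the corollaries

Let $\phi,\psi$ be as in the Theorem. Since $p>1$, we have $\beta:=\psi/v\in L^2(\nu)$. Inverting $P$ on tempered distributions gives
$$\alpha:=\phi/u=pM\beta\in L^2(\mu).$$

We also have $\beta=qM^*\alpha$. In case (I) this follows in the same way. In case (II), (9) shows that both $\psi$ and
$$u^{q-1}\phi=u^{(q-1)/2}\cdot u^{(q+1)/2}\alpha$$
belong to $e^{3|x|/4}L^2$. We may therefore test the second equation with $K\varphi$, for $\varphi\in C_c^\infty$, and obtain $\psi=qK(u^{q-1}\phi)$. Thus in both cases
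$$\alpha=pq\,MM^*\alpha.\tag{14}$$

The functions $\partial_iu/u$ solve (14). After subtracting a combination of the translation modes, we may assume that $\alpha$ is orthogonal to all of them in $L^2(\mu)$.

Fix a unit vector $e$, and consider functions that are odd under reflection in $e^\perp$. As in (11), $MM^*$ acts on them by a strictly positive kernel on $\{x\cdot e>0\}$. The eigenfunction $-\partial_eu/u$ is positive on this half-space. By the Perron–Frobenius theorem for compact self-adjoint operators, its eigenvalue $1/(pq)$ is the largest one on odd functions, and is simple. So the odd part of $\alpha$ is a multiple of $\partial_eu/u$, and it vanishes by orthogonality.

This holds for every $e$, so $\alpha$ is radial. Integrating (14) and using $pq\ne1$ gives $\alpha\in\mathcal H$. Proposition 7 then forces $\alpha=0$, and hence $\beta=0$. This proves the Theorem. ∎

*Proof of Corollary A.* Take $q=p$. If $(u,v)$ is the centered solution, then so is $(v,u)$. Hence $u=v$, and $u\in H^s$ by Lemma 5. Conversely, any positive $H^s$ solution $u$ lies in $L^{p+1}$, so $(u,u)$ is a solution by Lemma 4. For the kernel, apply the Theorem with $\psi=\phi$. ∎

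*Proof of Corollary B.* Write $\ell=(p+1)/p$ and $t=q+1$. The Theorem applies, after exchanging the two equations if $p<q$. Extremals are the functions $Kf$ for which $f$ maximizes $\|Kf\|_t/\|f\|_\ell$.

A maximizer exists by the Riesz rearrangement inequality and the compactness proved in Lemma 8. Any maximizer has constant sign, since $K>0$. Normalize it so that $f\ge0$ and $\|f\|_\ell=1$. Inequality (13) does not use radial symmetry, and it forces $Tf=f$. By Lemma 4, $f$ is a multiple of $v^p$ for a solution $(u,v)$, which is unique up to translation. ∎
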